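\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{\sc Theorem}
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{cor}{\sc Corollary}
\theoremstyle{definition}
\newtheorem{Def}{\bf Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\ray}{\mathfrak r}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\WW}{\mathcal W}
\newcommand{\BB}{\mathcal B}
\newcommand{\area}{\operatorname{Area}}

\title{Minimal surfaces with the area growth of many planes; the case of general position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction.}

Let $M$ be a properly immersed minimal surface in $\R^3$. The quotient $r^{-2}\area(M\cap B(r))$ is nondecreasing in $r$, and, following Meeks and Wolf \cite{MW}, we call its limit $A(M)$ the {\it area growth constant} of $M$. If $A(M)$ is finite, the surfaces $tM$ subconverge as $t\to0$ to stationary cones, the {\it limit tangent cones at infinity}. We say that $M$ {\it desingularizes} the distinct planes $P_1,\dots,P_m$ through the origin if $M$ is connected and embedded, and its only limit tangent cone is the union of these planes with multiplicity one. In this case $A(M)=m\pi$.

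For two planes the picture is complete. Every pair is desingularized by a singly-periodic Scherk surface \cite{Sch,Kar}. Meeks and Wolf \cite{MW} showed that there is no other desingularization with infinite symmetry group, and Bi \cite{Bi} has recently removed the symmetry hypothesis.

For three or more planes, existence is already in question. Karcher's saddle towers \cite{Kar} and Traizet's construction \cite{Tr} concern planes which are all parallel to one line, and they produce periodic surfaces. Kapouleas desingularized coaxial catenoids and planes \cite{Ka1}, and he has announced and outlined a theorem without symmetry for compact surfaces crossing along closed curves \cite{Ka2,Ka3}. None of these constructions allows three sheets to meet at an isolated point. In \cite[Section 1]{Ka3}, Kapouleas raises the problem of finding the missing models: minimal surfaces which do for three intersecting planes what Scherk's surfaces do for two. We solve this existence problem for all angles and for any number of planes in general position.

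\begin{thm}\label{thm1}
Let $P_1,\dots,P_m$, $m\ge2$, be distinct planes through the origin, no three of which contain a common line. Then there is a properly embedded minimal surface $M\subset\R^3$ of bounded curvature which desingularizes them. Along each of the $m(m-1)$ rays in which two of the planes meet, $M$ is asymptotic to a Scherk surface.
\end{thm}

The last sentence has the following meaning. As $x\in M$ diverges, with direction tending to the ray, the surfaces $M-x$ have nonflat limits, and all of these are translates of one Scherk surface. We call its period the period of $M$ along the ray.

\begin{cor}
Any three planes which have only the origin in common are desingularized by a properly embedded minimal surface with area growth constant $3\pi$.
\end{cor}

The uniqueness found by Meeks, Wolf and Bi turns out to be peculiar to two planes.

\begin{thm}\label{thm2}
If $m\ge3$, the ratio of the smallest to the largest period in Theorem \ref{thm1} can be made arbitrarily small. Hence each such collection of planes has infinitely many pairwise nonsimilar desingularizations.
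\end{thm}

We do not treat planes with multiplicity, or three planes through a line.

The idea of the proof is never to create a triple point. We add the planes one at a time. Each new plane is translated far from the origin, so that it meets the surface already built in disjoint smooth curves, and we insert very small Scherk handles along the noncompact ones. The closed curves are left as self-intersections, which later planes avoid, and are all removed at the end.

Section 2 describes the class of surfaces preserved by this induction. Section 3 contains the linear theory of a Scherk surface. In section 4 we insert the handles and determine their size, and in section 5 we correct the mean curvature, with estimates that are uniform out to infinity. The inductive step is completed in section 6. Along each closed curve one equation remains, which corresponds to sliding all of its handles at once. In section 7 we show that our noncompact surfaces have a renormalized area, and in section 8 we solve the remaining equations by maximizing it. Both theorems are deduced in section 9.

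Several ingredients have predecessors. Gluing with Scherk surfaces is due to Traizet \cite{Tr} and Kapouleas \cite{Ka1}, and the plan of letting their angle and size vary along a curve, subject to balancing, is Kapouleas' \cite{Ka2,Ka3}. We do not use his announced theorem. The transfer of the Jacobi operator to the sphere, with Dirichlet and Neumann comparison, follows Montiel and Ros \cite{MR}. The integral $\tau$ of section 3, and the device in section 7 of extending functions across strips to obtain an approximate Laplace equation, also occur in \cite{Bi}. The last step is a variational reduction of the usual Lyapunov--Schmidt kind.

\section{Admissible families of surfaces.}

Our intermediate surfaces are $C^{2,\alpha}$ manifolds and may be nonorientable. We write $\nu$ for a local unit normal. Normal scalar quantities, such as the mean curvature $H$ defined by $\Delta X=H\nu$, change sign with $\nu$, and in a family of immersions the normals are identified by continuity. We fix
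$$\delta=10^{-4},\qquad \alpha=\delta/4,$$
and a smooth even function $\chi$ which is $1$ on $[-1,1]$ and has support in $(-2,2)$. Put $r=(1+|x|^2)^{1/2}$. On a planar sector, the norm of $C^{j,\alpha}_a$ is the supremum of $r^{-a}$ times the scale invariant $C^{j,\alpha}$ norm on disks of radius $r/10$.

Fix the planes of Theorem \ref{thm1}. Around the rays $\ray$ of intersection choose closed round cones $C_\ray$, disjoint away from the origin, each meeting only two of the planes. Let $\PP$ be a set of $k$ of the planes. A ray is {\it used} if both of its planes lie in $\PP$, and {\it reserved} if exactly one does. For a reserved ray, let $U_\ray$ be the part of that plane which lies in $C_\ray$ and outside a large ball, and let $U'_\ray$ be the concentric sector of half the angle.

Suppose $X_0\colon\Sigma\to\R^3$ is a proper minimal immersion of bounded curvature, and that the sectors $U_\ray$ are identified with disjoint subsets of $\Sigma$. Let $Y$ be the Banach space of normal scalars on $\Sigma$ with norm
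$$\|f\|_Y=\|f\|_{C^{0,\alpha}_{-7/4}(\bigcup U_\ray)}+\sup_{x\notin\bigcup U'_\ray}r^3\|f\|_{C^{0,\alpha}(D_x)},$$
where $D_x$ is the intrinsic disk about $x$ of a small fixed radius. Enlarging the ball gives an equivalent norm.

\begin{Def}
An {\it admissible family} for $\PP$ consists of such an $X_0$ and proper immersions $X_p$ of $\Sigma$, defined for $p=(f,t)$ near $0$ in $Y\times\R^{k^2}$, with the following properties. The ball $B$ and the constants in (c) do not depend on $p$.
\begin{enumerate}
\item[(a)] $H(X_p)=f$. The map $p\mapsto X_p$ is smooth into $C^{2,\alpha}$ of each compact set, and $p\mapsto X_p-\mathrm{id}$ is smooth into $C^{2,\alpha}_{1/4}(U_\ray)$. At $p=0$, the $k^2$ Jacobi fields $\partial_{t_j}X\cdot\nu$ are linearly independent.
\item[(b)] The self-intersections of $X_0$ form finitely many disjoint closed curves, along each of which two annuli cross transversally. No $X_p$ has self-intersections outside $B$.
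\item[(c)] The metric and the function $r$ induced by $X_p$ are comparable to those induced by $X_0$. Let $\mathcal N$ be the set of points within $Cr^{1/4}$ of a used ray. Outside $B\cup\mathcal N$, the image consists of one graph over each plane of $\PP$, less a disk and strips of width $O(r^{1/4})$ about the used rays, with height $O(r^{1/4})$ and gradient $O(r^{-3/4})$. Its area in $\mathcal N\cap\{R\le r\le2R\}$ is $O(R^{5/4})$. Two of its points in $\mathcal N\setminus B$, near the same ray and with the same $r$, are joined in the surface by a path of length $O(r^{1/4})$.
\item[(d)] For each $p$, the variation fields $V=dX_p(\dot p)$ satisfy $|\nabla V|=O(r^{-3/4})$ for all $\dot p$ in a subspace of codimension at most $k(k-1)$.
\item[(e)] Along each used ray, $X_p$ is asymptotic in $C^1$ to a Scherk surface, whose period is continuous in $p$.
\end{enumerate}
\end{Def}

A single plane has an admissible family, as does any translate of it. Indeed, $\Delta\colon C^{2,\alpha}_{1/4}(\R^2)\to C^{0,\alpha}_{-7/4}(\R^2)$ has the constants as its kernel, and integration against $\frac1{2\pi}\log(|x-y|/(1+|y|))$ is a right inverse. So the implicit function theorem applies to the mean curvature of graphs.

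\section{The Jacobi operator of a Scherk surface.}

Up to similarity, the Scherk surfaces are given by
\begin{equation}\label{scherk}
\cos^2a\,\cosh\frac{x_1}{\cos a}-\sin^2a\,\cosh\frac{x_2}{\sin a}=\cos x_3,\qquad 0<a<\frac\pi2 .
\end{equation}
We use the following classical facts \cite{Kar}. The four wings converge exponentially to vertical half-planes. The Gauss map takes the quotient by the period conformally onto the sphere minus four points of the equator. The halves $0\le x_3\le\pi$ and $-\pi\le x_3\le0$ go to the two hemispheres.

Let $J=(e,E_1,E_2)$ be a basis of $\R^3$, regarded as a matrix. Associate to it the surface \eqref{scherk}, rotated and scaled so that its period is $e$, its wings are parallel to the half-planes $\R e\pm\R_+E_i$, and the $x_1$-axis bisects the angle $\theta$ between $\R e+\R_+E_1$ and $\R e+\R_+E_2$.

We parametrize all these surfaces by one surface $S$, with translation $T$ and quotient $\bar S=S/T$. The wings of $S$ carry coordinates $(z,y)$, $|y|\ge d_0$. Fix a smooth map $S_*=(z,y_1,y_2)\colon S\to\R^3$ with $S_*\circ T=S_*+(1,0,0)$, equal to $(z,y,0)$ on two wings and to $(z,0,y)$ on the other two. Fix a smooth $T$-invariant function $d\ge1$ which is $|y|$ on the wings and at most $d_0$ elsewhere. The parametrization is
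$$S_J=JS_*+Z_J .$$
Here $Z_J$ is $T$-invariant and smooth in $J$, and $Z_{cJ}=cZ_J$ for $c>0$. On each wing, $Z_J$ is normal to the asymptotic half-plane and tends exponentially to a constant, along with all its derivatives. Such parametrizations exist, for large $d_0$, when the Gram matrix of $J$, normalized to have trace one, ranges over a compact convex set: the graph coordinates trivialize the ends of the bundle of quotient surfaces, and the base is contractible. Constants below are uniform for $J$ in compact sets.

Let $\nu_J$ be the normal and $L_J=\Delta+|d\nu_J|^2$ the Jacobi operator of $S_J$. Let $|u|_j(x)$ be the $C^{j,\alpha}$ norm of $u$ on the unit ball about $x$, in a fixed periodic metric equal to $dz^2+dy^2$ on the wings. The Jacobi field $e\cdot\nu_J$ decays exponentially, and we define the {\it axial force} of a periodic function $h$ by
$$\langle h\rangle_J=\int_{\bar S}h\;e\cdot\nu_J\,dA .$$

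\begin{prop}\label{model}
\begin{enumerate}
\item As $D\to\infty$, the area of $\bar S\cap\{d\le D\}$ minus the area $2D(|e\times E_1|+|e\times E_2|)$ of the corresponding flat strips tends exponentially to $-\tau(\theta)|e|^2$, where $\tau$ is smooth and positive.
\item Let $h$ be periodic with $\langle h\rangle_J=0$. If $|h|_0$ decays at a fixed exponential rate, then $L_Ju=h$ has a periodic solution, linear in $h$ and smooth in $J$, which on each wing is an affine function of $y$ plus an exponentially decaying term. If instead $|h|_0\le1$ and $h$ is supported in $\{d\le\ell\}$, there is a periodic solution, linear in $h$, with $|\nabla u|_1\le C\ell$ and $|u|\le C\ell d$.
\item For $0<|\kappa|\le\pi$, the operator $L_J$ is invertible on the functions with $u\circ T=e^{i\kappa}u$ which are square integrable over a period. The inverse has norm at most $C\kappa^{-4}$.
\end{enumerate}
\end{prop}

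\begin{proof}
Take $e$ vertical. The horizontal part of the position vector has tangential divergence $1+\nu_3^2$, and its flux through $\{d=D\}$ is the flat area, up to an exponentially small error. This proves statement 1, with $\tau|e|^2=\int_{\bar S}\nu_3^2$.

The Gauss map changes $L_Ju=h$ into $(\Delta_{S^2}+2)u=2h/|d\nu|^2$. For exponentially decaying $h$, the right side is in $L^q(S^2)$ for some $q>1$. So there is a H\"older continuous solution on the sphere as soon as $h$ is orthogonal to $\nu_1,\nu_2,\nu_3$. The last condition is our hypothesis. By Green's formula, the first two can be arranged by subtracting from $u$ functions which are linear in $y$ on two adjacent wings and zero on the others, because the limit normals of these wings span the horizontal plane. Normalizing the solution on the sphere makes it linear in $h$ and smooth in $J$. If $h$ is supported in $\{d\le\ell\}$, first solve the flat Laplace equation on each cylindrical end, with gradient $O(\ell)$. Since $L_J$ differs from the flat Laplacian by exponentially decaying coefficients, we are back in the first case. This proves statement 2.

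For statement 3, let $Q(u)=\int|\nabla u|^2-|d\nu|^2|u|^2$ and $\|u\|_*^2=\int|\nabla u|^2+|d\nu|^2|u|^2$, the integrals being over a period. We view $u$ as a pair of $H^1$ functions $u_\pm$ on the hemispheres, with $u_+=u_-$ on two arcs of the equator and $u_+=e^{i\kappa}u_-$ on the other two.

Suppose both $u_\pm$ have mean zero. The Neumann spectrum of a hemisphere begins $0,2,2,6$. Hence $u_\pm=a_\pm\cdot(\nu_1,\nu_2)+u'_\pm$ with $Q(u)\ge c\|u'\|_*^2$. The matching conditions and the trace inequality give
$$|a_+-a_-|+|a_+-e^{i\kappa}a_-|\le C\|u'\|_* .$$
Thus $Q\ge c\kappa^2\|\cdot\|_*^2$ on a subspace of codimension two.

Next let $u_\pm=a_\pm\nu_3$ with $a_\pm\in\mathbb C$, so that $Q(u)=0$. By Green's formula, $Q(u,v)$ is $a_--a_+$ times the integral of $\bar v_+$ over the first pair of arcs, plus $e^{i\kappa}a_--a_+$ times its integral over the second pair. Let $b^2$ be the sum of the squared moduli of these coefficients. A combination $v$ of two bump functions, linear in $a_\pm$, has $Q(u,v)=b^2$ and $\|v\|_*\le Cb$. For a small fixed $t>0$ we get $Q(u-tv)\le-tb^2$. Thus $Q\le-c\kappa^2\|\cdot\|_*^2$ on a subspace of dimension two.

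By the min-max principle, the spectrum of $Q$ relative to $\|\cdot\|_*$ avoids $(-c\kappa^2,c\kappa^2)$. Finally, $\|u\|_{L^2}\le C|\kappa|^{-1}\|u\|_*$. On the wings this is the Poincar\'e inequality on a circle with twist $\kappa$, and elsewhere $|d\nu|$ is bounded below. Using this inequality twice gives statement 3.
\end{proof}

\section{Inserting handles along a double curve.}

In this section and the next, $X_p\colon\Sigma\to\R^3$ is an admissible family or the disjoint union of two of them. We are given a finite union $\Gamma$ of disjoint transverse double curves of $X_0$, free of triple points. Closed components of $\Gamma$ are as in (b). Each end of a noncompact component runs out in a cone $C_\ray$, where the two sheets are reserved sectors of the two families. The size of the handles is governed by a small parameter $\ve$, and constants are independent of $\ve$.

\subsection{The surfaces.}

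Parametrize each component of $\Gamma$ by $\gamma_0(s)$ in such a way that
\begin{equation}\label{law}
I=\tau(\theta)\,|\gamma_0'|^2\quad\text{is constant,}
\end{equation}
where $\theta(s)$ is the angle between the sheets. Take $I=1$ on noncompact components. On a closed one take $I\in[1,2]$ so that the period of $s$ lies in $\ve\Z$. On both sheets use Fermi coordinates $(s,n)$, for $|n|\le4cr$. In these {\it tubes}, $r$ stands for the comparable function $(1+s^2)^{1/2}$, or for $1$ on a closed curve. For small $c$, the tubes contain no other self-intersections, and their ends lie in the sectors $U'_\ray$. Elliptic regularity gives $|\partial^jX_0|\le C_jr^{1/4-j}$ for $j\ge2$ in these coordinates. Set
$$\om=r^{-7/4},\qquad \rho=r/\ve,\qquad \ell=\rho^{\delta},$$
and note that $\rho^{-7/4}\le\ve\om\le\rho^{-1}$.

The handles will be moved along $\Gamma$ by a function $\sigma(s)$, with norm
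$$\|\sigma\|=|\sigma(0)|+|\sigma'(0)|+\sup\om^{-1}\big(|\sigma''|+\ve\ell|\sigma'''|\big).$$
Let $q(s)$ equal $\sigma'(\pm\infty)$ for $\pm s\ge2$, with a fixed smooth interpolation in between. On closed curves let $q=0$. Let $\xi_i(s)$ be the value of $X_p-X_0$ at $(s,0)$ on sheet $i$. There is a unique $b(s)\perp\gamma_0'(s)$ such that each $b-\xi_i$ is tangent to sheet $i$, say $b-\xi_i=a_i\partial_sX_0+\hat a_i\partial_nX_0$. Define
$$N=X_p+\chi\Big(\frac n{2cr}\Big)\Big[(a_i+\sigma)\,\partial_sX_0+(\hat a_i+qn)\,\partial_nX_0\Big]$$
on the tubes, and $N=X_p$ elsewhere. At $n=0$, both sheets $N_1,N_2$ of $N$ equal
\begin{equation}\label{gamma}
\gamma=\gamma_0+b+\sigma\gamma_0' .
\end{equation}
We always assume $\|p\|+\|\sigma\|\le C\ve^{1/10}$.

\begin{lem}\label{outer}
The map $(p,\sigma)\mapsto H(N)-f$ is smooth into $Y$, with values supported in the tubes. It vanishes at the origin together with its derivative, and its second derivative is $O(\ve^{-2\alpha})$.
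\end{lem}

\begin{proof}
The scale invariant H\"older norm of $\sigma''$ is at most $C\om\rho^\alpha\|\sigma\|$, which gives the bound on compact sets. In a sector write $N=(N^\top,u)$, where $u$ is the height over the plane. Then $H(N)$ is a sum of terms $\nabla^2u$ and $\nabla u\,\nabla^2N^\top$, with coefficients smooth in $\nabla N$. So $H$ is smooth from $C^{2,\alpha}_1\times C^{2,\alpha}_{1/4}$ to $C^{0,\alpha}_{-7/4}$. The height components of $\partial_sX_0$ and $\partial_nX_0$ are $O(r^{-3/4})$, so $\sigma$ contributes at most $C\ve^{-\alpha}\|\sigma\|$ to the norm in this product space. The derivative at the origin vanishes since $N-X_p$ is tangent to the minimal surface $X_0$.
\end{proof}

Put $\Psi(s,n_1,n_2)=N_1(s,n_1)+N_2(s,n_2)-\gamma(s)$ and $J(s)=d\Psi(s,0,0)$. Let $J_0$ be the value of $J$ for $(p,\sigma)=0$. The term $qn$ was included so that
\begin{equation}\label{dil}
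J=(1+q)J_0+O\big(r^{-3/4}(\|p\|+\|\sigma\|)\big).
\end{equation}

Form $\Sigma_\ve$ by deleting the strips $|n|<\ve d_0$ from both sheets and attaching $S$, or a quotient of $S$ by a power of $T$, by $(s,n)=\ve(z,y)$. We write $s=\ve z$ on all of $S$, and use the norms $|\cdot|_j$ of $S$ throughout the tubes.

To avoid losing derivatives we use two mollifications, both with even, compactly supported kernels. At $x\in S$, let $\tilde J$ be the value at $s$ of $J$ mollified at scale $\ve d(x)$. Let $\tilde\Psi$ be $\Psi$ mollified at scale $\ve$, joined to $\Psi$ by the cutoff $\chi(|(n_1,n_2)|/\ve d_1)$. Here $d_1\ge3d_0$ is fixed so that the cutoff is $1$ on $\ve S_*(\{d\le3d_0\})$. For functions $w_1$ and $w$ to be chosen, define $M\colon\Sigma_\ve\to\R^3$ by
\begin{equation}\label{ansatz}
M=\tilde\Psi(\ve S_*)+\ve\,\chi\Big(\frac{d}{c\rho}\Big)Z_{\tilde J}+\ve^2(w_1+w)\,\nu_{J_0(s)}
\end{equation}
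where $d\le2c\rho$, and by $M=N$ elsewhere. Transfer a function $g$ from $\Sigma$ to $\Sigma_\ve$ by $\iota g=(1-\chi(d/d_1))g$, and set
$$D=H(M)-\iota H(N).$$
We write $D_f,D_\sigma,D_w$ for the partial derivatives of $D$ at $(p,\sigma,w)=0$.

\subsection{The mean curvature and the size of the handles.}

\begin{prop}\label{est}
One can choose $w_1$, independent of $(p,\sigma)$, so that the following hold when $w=0$.
\begin{enumerate}
\item $D$ and its derivatives in $(p,\sigma)$ are $O(\om(d^{-1}+\rho^{-1/4}))$ in the norm $|\cdot|_0$.
\item At $(p,\sigma)=0$ we have $|D|_0\le C\om\rho^{-1/4}$.
\item If $\|\sigma\|\le1$, then $D_\sigma\sigma=\Phi_\sigma(s,x)+O(\om/\ell)$. Here $\Phi_\sigma$ is periodic in $x\in S$, satisfies $|\Phi_\sigma|+\ve\ell|\partial_s\Phi_\sigma|\le C\om$, and has axial force
$$\langle\Phi_\sigma(s,\cdot)\rangle_{J_0(s)}=-2I\sigma''(s).$$
\end{enumerate}
\end{prop}

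\begin{proof}
We first take $w_1=0$. Let $\nabla$ denote differentiation on $S$, and write the mean curvature in coordinates as $H(X)=\Xi(\nabla X)\cdot\nabla^2X$, with $\Xi$ smooth. Where $|n|\le2cr$, the second derivatives of $N$ in $(s,n)$ are $O(\om)$ in the norm $|\cdot|_0$. Freeze $J=J(s)$ at the point under consideration. Then
$$|\tilde J-J|+|d\tilde\Psi-J|\le C\ve\om d,\qquad|\nabla^j\tilde J|\le C_j\ve\om d^{1-j}\quad(j\ge1).$$
So the first and second derivatives of $M/\ve$ differ from those of $S_J$ by $O(\ve\om d)$ and $O(\ve\om)$. As $S_J$ is minimal, $D=O(\om)$ for bounded $d$.

For large $d$ write $M/\ve=N/\ve+Z$. Then
$$\ve D=\big[\Xi(\nabla M/\ve)-\Xi(\nabla N/\ve)\big]\cdot\nabla^2N/\ve+\Xi(\nabla M/\ve)\cdot\nabla^2Z .$$
Each term in which $Z_J$ is differentiated in $x$ decays exponentially in $d$. The only one of these without a small factor is $\Xi\cdot\nabla^2Z_J$. It vanishes when $\Xi$ is evaluated at $\nabla S_J$, so it is $O(\ve\om d\,e^{-cd})$. In the other terms the derivatives of $Z$ fall on $\tilde J$ or on the cutoff, and they are $O(\ve\om/d+\rho^{-2})$. This gives the bound in statement 1. Variations of $N$ also have bounded gradient and second derivatives $O(\om)$, and $H(S_J)=0$ for all $J$. So the same computation bounds the derivatives in $(p,\sigma)$ of every order.

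If $N$ is $C^3$, one more term of Taylor's formula gives
\begin{equation}\label{two}
D=h(J,J_2;x)+O\big(\ve\sup|\partial^3N|+\om\rho^{-1/4}\big),
\end{equation}
and likewise for linearizations in $C^3$ directions. Here $J_2=d^2\Psi(s,0,0)$, and the supremum is taken within distance $C\ve d$. The function $h$ is smooth in $J$, linear in $J_2$, and periodic in $x$. It decays exponentially in $d$, because the term $\nabla^2\tilde J$, which caused the slow decay above, now belongs to the error.

We claim that, for any smooth parametrization $N$ of two minimal sheets which agree at $n=0$,
\begin{equation}\label{force}
\langle h\rangle_J=-\frac d{ds}\big(\tau(\theta)|\gamma'|^2\big).
\end{equation}
This identity is local and does not involve $\ve$, so we may check it by letting $\ve\to0$. Write $\mathcal I=\tau(\theta)|\gamma'|^2$. Reparametrize the sheets by compactly supported flows which both induce the field $\sigma\partial_s$ on $n=0$. This gives families $N_t$ and $M_t$, and $\dot{\mathcal I}=\sigma\mathcal I'+2\sigma'\mathcal I$. We compute the derivative of the area of $M_t$ in two ways.

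On $\{d\le\log^2\ve\}$, Proposition \ref{model} shows that the area of $M_t$ minus that of $N_t$ is $-\ve^2(\mathcal I+o(1))$ per period, and there are $1/\ve$ periods per unit of $s$. On the rest, $M_t$ is a perturbation of order $\ve$ of the minimal surface $N_t$. Along the boundary $d=\log^2\ve$ the perturbation is normal up to $O(\ve^2\log^2\ve)$, so it changes the area by $o(\ve)$. The same estimates hold for the $t$-derivatives, and the area of $N_t$ is constant. Hence the derivative is
$$-\ve\int\dot{\mathcal I}\,ds+o(\ve)=\ve\int\sigma\mathcal I'\,ds+o(\ve).$$
On the other hand, it equals $-\int H(M)\,\dot M\cdot\nu$. On $\{d\le\log^2\ve\}$ we have $\dot M=\sigma\gamma'+O(\ve d)$ and $H(M)=h+O(\ve)$. Elsewhere $H(M)$ and $\dot M\cdot\nu$ are both $O(\ve)$. So the derivative is $-\ve\int\sigma\langle h\rangle\,ds+o(\ve)$, and \eqref{force} follows.

By \eqref{law} and \eqref{force}, the function $h$ has zero axial force when $(p,\sigma)=0$. Let $u(s,\cdot)$ be the solution of $L_{J_0(s)}u=-h$ from Proposition \ref{model}, and put
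$$w_1=\chi(d/\rho^{1/4})\,u(s,x).$$
Then $\nabla w_1=O(\om)$ and $\nabla^2w_1=O(\om(e^{-cd}+\rho^{-1/4}))$, so statement 1 remains true. In \eqref{two}, the function $h$ is now replaced by
$$\Phi=h+L_J(w_1\,\nu_{J_0}\cdot\nu_J),$$
where $L_J$ acts with $s$ frozen. At $(p,\sigma)=0$, the function $\Phi$ vanishes for $d\le\rho^{1/4}$ and is $O(\om\rho^{-1/4})$. Since all derivatives of $X_0$ are controlled, statement 2 follows.

For statement 3, linearize \eqref{two} in the direction $\sigma$. The variation $\dot N$ satisfies $\ve|\partial^3\dot N|\le C\om/\ell$. Hence $D_\sigma\sigma=\dot\Phi+O(\om/\ell)$, and $\dot\Phi$ obeys the stated bounds. Green's formula gives $\langle\Phi\rangle_J=\langle h\rangle_J$ for every $J$. We differentiate this identity. As $\Phi$ vanishes for $d\le\rho^{1/4}$, the variation of $e\cdot\nu_J\,dA$ contributes only an exponentially small term. As $\dot N$ is an infinitesimal reparametrization and $\mathcal I=I$ is constant, \eqref{force} shows that the variation of $\langle h\rangle$ is $-2I\sigma''$. An exponentially small correction of $\dot\Phi$ gives $\Phi_\sigma$.
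\end{proof}

\section{Correcting the mean curvature.}

We now solve the mean curvature equation, up to one multiplier for each closed curve.

\subsection{The linear problem near the handles.}

The normals of a Scherk surface span $\R^3$. So there is a unique function of the form $\psi_J=\chi(d/d_0)\,v\cdot\nu_J$, with $v=v(J,s)\in\R^3$, such that
\begin{equation}\label{psi}
\int_{\bar S}\psi_J\,\nu_J\,dA=\gamma_0'(s)/|\gamma_0'(s)|^2 .
\end{equation}
Write $\psi=\psi_{J_0(s)}$; it has axial force one. Let $L$ be the operator whose coefficients at each point are those of $L_{J_0(s)}$.

\begin{lem}\label{solver}
There are linear operators $\WW$ and $\FF$ with the following properties. Let $g$ be supported in $\{d\le2\ell\}$, with $|g|_0\le\om$. Then $\WW g$ is supported in $\{d\le C\ell^{40}\}$, $\FF g$ is a function of $s$, and
$$|\WW g|_2\le C\om\ell^{37},\qquad|L\WW g-g+(\FF g)\psi|_0\le C\om/\ell,$$
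$$|\FF g|+\ve\ell|(\FF g)'|\le C\om\sup(|g|/\om).$$
Suppose further that $g=\chi(d/\ell)\Phi(s,x)$, where $\Phi$ is periodic in $x$, has zero axial force for each $s$, and satisfies $|\Phi|+\ve\ell|\partial_s\Phi|\le\om$. Then $|\FF g|_0\le C\om/\ell$.
\end{lem}

\begin{proof}
Choose a partition of unity $\phi_a(z)$, with $\phi_a$ supported in $|z-z_a|\le\Lambda_a=\ell(z_a)^{40}$ and $|\phi_a'|\le C/\Lambda_a$. We arrange that the intervals $|z-z_a|\le4\Lambda_a$ have bounded overlap. On each of them $\om$, $\ell$ and $\rho$ are constant up to bounded factors. It suffices to treat one piece $g_a=\phi_ag$. We divide by $\om$, write $\Lambda=\Lambda_a$, and freeze $J_0$ and $\ell$ at $z_a$.

Let $\beta(z)=\ell^{-4}\beta_0(z/\ell^4)$, where the Fourier transform of $\beta_0$ is $\chi$. Define
$$G(\zeta,x)=\sum_{j\in\Z}\beta(\zeta-z(x)-j)\,g_a(T^jx).$$
This function is periodic in $x$, and $|\partial_\zeta^jG|_0\le C_j\ell^{-4j}$. Its axial force is
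\begin{equation}\label{avg}
F(\zeta)=\int_S\beta(\zeta-z)\,g_a\;e\cdot\nu\,dA .
\end{equation}
Solve $Lu(\zeta,\cdot)=G(\zeta,\cdot)-F(\zeta)\psi$ by Proposition \ref{model}, and set $w'(x)=\chi(d/\ell^2)\,u(z(x),x)$. The cutoff produces an error $O(\ell/\ell^2)$. Derivatives in $\zeta$ produce an error $O(\ell^3/\ell^4)$. Therefore $|w'|_2\le C\ell^3$ and
$$Lw'=g'-F\psi+O(1/\ell),\qquad g'=\sum_j\beta(j)\,g_a\circ T^j .$$

Decompose $L^2(S)$ under $T$ by Fourier series. By Poisson's formula, the map $g_a\mapsto g_a-g'$ has multiplier $1-\chi(\ell^4\kappa)$, which vanishes for $|\kappa|\le\ell^{-4}$. Statement 3 of Proposition \ref{model} then gives a solution of $Lw''=g_a-g'$ with
$$\|w''\|_{L^2(S)}\le C\ell^{16}(\Lambda\ell)^{1/2}\le C\ell^{37}.$$
By interior estimates, $|w''|_2\le C\ell^{37}$.

Let $\chi_a=\chi((z-z_a)/2\Lambda)$. The contributions of this piece to $\WW g$ and $\FF g$ are $\chi_a\,\chi(d/\Lambda)(w'+w'')$ and $\chi_aF$. The last cutoffs cost $O(\ell^{37}/\Lambda)$, and unfreezing $J_0$ costs $O(\ell^{37}\Lambda/\rho)$. Both are $O(1/\ell)$. The bound on $\FF g$ follows from \eqref{avg} and the decay of $e\cdot\nu$.

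For the final statement, evaluate \eqref{avg} one period at a time. If $\beta\phi_a$ and $s$ are frozen on each period, $J_0(\ve z_a)$ is replaced by $J_0(s)$, and $\chi(d/\ell)$ is dropped, each period contributes zero. These changes cost $O(\ell^{-4}+\ell^{-1}+\Lambda/\rho+e^{-c\ell})$ in total.
\end{proof}

\subsection{The nonlinear problem.}

Let $\TT$ be the space of functions on $\Sigma_\ve$ supported in $\{d\le2c\rho\}$, with norm
$$\|g\|_\TT=\sup\frac{|g|_0}{\om\,(d^{-1}+\ell^{-1/2})} .$$
Write $\chi_\ell=\chi(d/\ell)$. Passing from H\"older norms at scale $\ve$ to those at scale $r$ costs a factor $\rho^\alpha=\ell^{1/4}$. Hence
\begin{equation}\label{transfer}
\|(1-\chi_\ell)g\|_Y\le C\ve^{\delta/4}\|g\|_\TT .
\end{equation}
To $g=(g_1,g_2)\in Y\times\TT$ we assign $f,\sigma,\lambda,w$ by the linear rules
\begin{equation}\label{inverse}
\begin{aligned}
f&=g_1+(1-\chi_\ell)g_2,&\qquad u&=\chi_\ell(g_2-D_ff),\\
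-2I\sigma''-\lambda&=\FF u,& v&=\chi_\ell D_\sigma\sigma+2I\sigma''\psi,\qquad w=\WW(u-v).
\end{aligned}
\end{equation}
On a noncompact curve we take $\lambda=0$ and $\sigma(0)=\sigma'(0)=0$. On a closed curve, $\lambda$ is the constant which makes the equation for $\sigma$ solvable, and we require $\oint\sigma\,ds=0$. By Proposition \ref{est} and Lemma \ref{solver},
$$\|f\|_Y+\|\sigma\|+|\lambda|+\sup\frac{|w|_2}{\om\ell^{37}}+\|Lw\|_\TT\le C\|g\| .$$
We also allow finitely many parameters $\mathbf t$. These are the parameters $t$ of the family $X_p$, and the coefficients of an affine function which is added to $\sigma$ on each noncompact curve. Substitute all of this in \eqref{ansatz}, and put
$$\EE(g,\mathbf t)=\big(H(N)-f,\;\;D-\lambda\psi_{\tilde J}-\chi_\ell g_2\big).$$
With $\pi(g)=\iota g_1+g_2$, the definitions give
\begin{equation}\label{identity}
H(M)=\lambda\psi_{\tilde J}+\pi\big(g+\EE(g,\mathbf t)\big).
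\end{equation}

\begin{prop}\label{contract}
The map $\EE$ is smooth into $Y\times\TT$ for $\|g\|+|\mathbf t|\le\ve^{1/10}$, and
$$\|\EE(0)\|\le C\ve^{1/5},\quad\|\partial_g\EE(0)\|\le C\ve^{\delta/2},\quad\|\partial_{\mathbf t}\EE(0)\|\le C,\quad\|d^2\EE\|\le C\ve^{-1/100}.$$
Consequently, for small $\ve$ the equation $g+\EE(g,\mathbf t)=g^0$ has a unique solution in this ball for $(g^0,\mathbf t)$ near $0$. It depends smoothly on $(g^0,\mathbf t)$, and $\|g\|\le C\ve^{1/5}$ at $(g^0,\mathbf t)=0$. The surface $M$ is embedded in the tubes.
\end{prop}

\begin{proof}
Lemma \ref{outer} takes care of the first component. For the second, the bounds on $\EE(0)$ and $\partial_{\mathbf t}\EE(0)$ come from Proposition \ref{est}, which also controls all derivatives of $D|_{w=0}$.

On the support of $w$, the derivatives of $M/\ve$ are within $C\ell^{40}/\rho$ of those of $S_J$. Hence
\begin{equation}\label{wpart}
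D-D|_{w=0}=L_J(w\,\nu_{J_0}\cdot\nu_J)+O(\om\ell^{80}/\rho),
\end{equation}
with $J$ and $J_0$ frozen. Since $S_{cJ}=cS_J$, formula \eqref{dil} shows that the first term on the right is
$$(1+q)^{-2}Lw+O(r^{-3/4}\om\ell^{37}).$$
Both error terms are Taylor remainders, and their derivatives in $(g,\mathbf t)$ satisfy the same bounds. Now $Lw$ is bounded in $\TT$, and $r^{-3/4}\ell^{38}\le\ve^{-1/100}$. This proves smoothness and the bound on $d^2\EE$.

By \eqref{wpart} and Lemma \ref{solver}, for $\|g\|\le1$ we have
$$D_ww=u-v-(\FF u)\psi+(\FF v)\psi+O(\om/\ell).$$
Using \eqref{inverse}, the second component of $\partial_g\EE(0)g$ becomes
$$(1-\chi_\ell)(D_ff+D_\sigma\sigma)+(\FF v)\psi+O(\om/\ell).$$
The first term is $O(\om/\ell)$ by statement 1 of Proposition \ref{est}. By statement 3, $v=\chi_\ell(\Phi_\sigma+2I\sigma''\psi)+O(\om/\ell)$, and the function in parentheses has zero axial force. So $\FF v=O(\om/\ell)$ by Lemma \ref{solver}. A function which is $O(\om/\ell)$ has norm $O(\ve^{\delta/2})$ in $\TT$. The contraction principle now applies.

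Finally, fix a large constant $d_2$. On $\{d\le2d_2\}$, the surface $M/\ve$ is locally $C^1$-close to a translate of $S_{J(s)}$. On $\{d\ge d_2\}$, it is a $C^1$-small perturbation of the four half-sheets of $N/\ve$. The perturbation is bounded, while the half-sheets separate linearly in $d$. So $M$ is embedded in the tubes.
\end{proof}

\section{Adding one more plane.}

The inductive step is the following.

\begin{prop}\label{add}
If $\PP$ has an admissible family and $P\notin\PP$ is another of the given planes, then $\PP\cup\{P\}$ has an admissible family. The periods along the newly used rays can be taken arbitrarily small, and the others arbitrarily close to their previous values.
\end{prop}

\begin{proof}
Let $k$ be the number of planes in $\PP$. By Sard's theorem, there is a translate of $P$ which misses $B$ and is transverse to $X_0$. By (b), the intersection is an embedded one-manifold, and there are no triple points. By (c), outside a compact set it consists of one arc in each of the $2k$ cones about the rays in which $P$ meets the planes of $\PP$. Hence it has $k$ noncompact components and finitely many closed ones. The closed ones have annular neighborhoods in both sheets, because $P$ is two-sided.

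Let $\Gamma$ be the union of the noncompact components, and apply Proposition \ref{contract} to the disjoint union of the given family and the family of the translated plane. The number of parameters $\mathbf t$ is $k^2+1+2k=(k+1)^2$. By \eqref{identity}, the solution with $(g^0,\mathbf t)=0$ is minimal.

Let $\hat Y$ be the space attached to this minimal surface as in section 2. For $\hat f\in\hat Y$ put
$$g^0=\big((1-\chi(d/2d_1))\hat f,\;\chi(d/2d_1)\hat f\big).$$
Since $\hat f$ is $O(r^{-3})$ in the newly used cones, this defines a bounded map into $Y\times\TT$, with norm depending on $\ve$. Also $\pi(g^0)=\hat f$. We obtain immersions $M$ with $H(M)=\hat f$, depending smoothly on $(\hat f,\mathbf t)$ near $0$. On the far parts of the remaining reserved sectors, $M=X_p$. This gives (a), except for the independence of the Jacobi fields.

Suppose independence fails along a sequence $\ve\to0$, so that $V\cdot\nu\equiv0$ for the variation $V$ of $M$ in some unit direction $\dot{\mathbf t}$. Differentiating the fixed point equation gives $\dot g=O(1)$. Lemma \ref{outer} gives $\dot g_1=o(1)$, and then \eqref{transfer} gives $\dot f=o(1)$. On compact subsets of $\Sigma\setminus\Gamma$, therefore,
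$$V\cdot\nu=\sum_j\dot t_j\,\partial_{t_j}X\cdot\nu+o(1),$$
where the sum is over the $k^2+1$ old parameters. So these $\dot t_j$ tend to zero. On some curve, then, the initial values of $\dot\sigma$ stay away from zero. As $\dot\sigma''$ is bounded, $|\dot\sigma(s)|\ge c>0$ for some $s\in[0,1]$. On the handle at $s$ we have $V=\dot\gamma(s)+o(1)$, and the normals there span $\R^3$. Thus $\dot\gamma(s)\to0$, which contradicts \eqref{gamma}.

Outside the tubes, $M=X_p$. Far out and away from the newly used cones, the two families are disjoint by (c). Transverse closed double curves are stable. With the last statement of Proposition \ref{contract}, this proves (b).

Properties (c) and (e), and the curvature bound, need checking only in the newly used cones. There the sheets of $N$ are graphs with the bounds in (c). We have $M-N=O(\ve)$ on the wings, with gradient $O(r^{-3/4})$ for $|n|\ge r^{1/4}$. Near $\gamma$, the surface is uniformly close to $\ve S_{J(s)}$, which gives the statements on area, paths and curvature. Since $J'=O(\om)$ is integrable, $J$ has limits as $s\to\pm\infty$, and the remaining corrections in \eqref{ansatz} tend to zero. So (e) holds, with periods $\ve|\gamma'(\pm\infty)|$. The old periods change little because $p\to0$ as $\ve\to0$.

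For (d), require that the induced variation of the old family lie in its distinguished subspace, and that $\dot\sigma'(\pm\infty)=0$ on each curve. These are at most $k(k-1)+2k=(k+1)k$ linear conditions. They give $\dot q=0$ and $\dot\sigma'=O(r^{-3/4})$, so the gradient of $\dot N$ and the variation of $\tilde J$ are $O(r^{-3/4})$. The contribution of $\dot w$ is $O(\om\ell^{37})$, which is smaller. This proves (d).
\end{proof}

\section{Existence of a renormalized area.}

Let $X_p$ be an admissible family for $k$ planes. Let $K\subset\Sigma$ be a compact set on whose interior the Jacobi fields in (a) are independent. Let $Y_K$ be the space of $f\in Y$ supported in $K$. Near $0$ in $Y_K\times\R^{k^2}$, consider the one-form
$$\vartheta(\dot p)=\int_\Sigma f\;V\cdot\nu\,dA,\qquad V=dX_p(\dot p).$$
For a closed surface, $-\vartheta$ would be the differential of area. Here a contribution from infinity intervenes, and we remove it by choosing the parameters $t$.

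\begin{prop}\label{exact}
There is a smooth map $t(f)$, defined near $0$ in $Y_K$, with $t(0)=0$, on whose graph $\vartheta$ is the differential of a function $\mathcal A(f)$.
\end{prop}

The proof rests on the next lemma.

\begin{lem}\label{iso}
At each $p$, the two-form $\Omega=d\vartheta$ vanishes on a subspace of codimension at most $k^2$.
\end{lem}

\begin{proof}
Let $\BB$ be the second derivative of area at $X_p$. In an orthonormal tangent frame,
$$\BB(V,W)=\int\sum_a(\nabla_aV\cdot\nu)(\nabla_aW\cdot\nu)+\operatorname{div}V\operatorname{div}W-\sum_{a,b}(e_a\cdot\nabla_bV)(e_b\cdot\nabla_aW).$$
On a plane, the last two terms are a sum of Jacobians, so they integrate to zero if $V,W$ are locally Lipschitz and one has compact support. If $V$ is a variation field of our family, then $\BB(V,\Phi)=0$ for every $\Phi$ with compact support outside $K$. If $\eta$ has compact support and is $1$ on $K$, then $-\vartheta$ is the first variation of area in the direction $\eta V$. Hence
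\begin{equation}\label{Omega}
\Omega(V,W)=\BB(W,\eta V)-\BB(V,\eta W),
\end{equation}
and the integrand on the right is supported where $\nabla\eta\ne0$.

Let $V$ come from the subspace in (d), so that $V=O(r^{1/4})$ and $\nabla V=O(r^{-3/4})$. Regard its restriction to the graph over $P_i$ as a function on $P_i$, and interpolate across the missing strips and disk. By the path condition in (c), we obtain a field $V_i$ on all of $P_i$ with the same bounds. Let $v_i$ be its component along the unit normal $\nu_i$ of $P_i$. We claim that
\begin{equation}\label{log}
v_i=a_i\log r+c_i+v_i',\qquad\int_{R\le r\le2R}|v_i'|=O(R^{3/2}).
\end{equation}

No three planes share a line. So there is a smooth vector field $\mathbf n$ on $\R^3\setminus\{0\}$, homogeneous of degree zero and supported in a conical neighborhood of $P_i$, with $\mathbf n\cdot\nu_i=1$ near $P_i$ and $\mathbf n\cdot\nu_j=0$ near $P_j$ for $j\ne i$. Let $\phi$ be a test function on $P_i$ supported far out, extended to be constant along $\nu_i$. We use the identity $\BB(V,(\phi\mathbf n)\circ X_p)=0$.

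Complete each graph across its strips with bounded gradient, and in this identity replace the integral over the surface by the sum of the flat integrals over the planes. In $\{R\le r\le2R\}$, this changes the coefficients by $O(R^{-3/4})$, and adds or removes regions of area $O(R^{5/4})$. The Jacobian terms then integrate to zero, and by the choice of $\mathbf n$ only the plane $P_i$ contributes. Therefore, outside a disk,
$$\Delta v_i=\operatorname{div}\mu_1+\mu_2,$$
where $\mu_1$ and $\mu_2$ are measures of mass $O(R^{1/2})$ and $O(R^{-1/2})$ in that annulus.

Sum the Newtonian potentials over dyadic annuli. The potential of $\operatorname{div}\mu_1$ has mean absolute value $O(R^{-1/2})$ on $\{R\le r\le2R\}$. So has that of $\mu_2$, once a multiple of $\log r$ is subtracted. What remains of $v_i$ is harmonic outside a disk and grows sublinearly, so it has the form $a\log r+c+O(1/r)$. This proves \eqref{log}.

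The numbers $a_i$ are linear in $V$. Requiring them to vanish leaves a subspace of codimension at most $k(k-1)+k=k^2$. Let $V,W$ lie in it, and take $\eta=\chi(r/R)$ in \eqref{Omega}. The integrand is $O(R^{-3/2})$, so the same replacement gives
$$\Omega(V,W)=\sum_i\int_{P_i}(v_i\nabla w_i-w_i\nabla v_i)\cdot\nabla\eta+O(R^{-1/4}).$$
By \eqref{log},
$$\int v_i\nabla w_i\cdot\nabla\eta=-c_i\int w_i'\,\Delta\eta+\int v_i'\,\nabla w_i\cdot\nabla\eta=O(R^{-1/4}),$$
and similarly for the other term. Now let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exact}]
By the lemma, $\Omega$ has rank at most $2k^2$ everywhere. At $p=0$ it vanishes on $\{0\}\times\R^{k^2}$, and it pairs $\dot f$ with $\partial_{t_j}$ by $\int\dot f\,\partial_{t_j}X\cdot\nu$. This pairing has rank $k^2$. So $\Omega$ has rank $2k^2$ at $0$, and hence near $0$.

The kernel of a closed two-form of constant rank is integrable. By the Frobenius theorem, $\Omega$ is locally the pullback of a symplectic form under a submersion $\Pi$ onto a manifold of dimension $2k^2$. The differential of $\Pi$ maps $\{0\}\times\R^{k^2}$ isomorphically onto a Lagrangian subspace. By Darboux's theorem, there is a Lagrangian submanifold through $\Pi(0)$ transverse to this subspace. Its preimage is a graph $t=t(f)$ on which $d\vartheta=0$, and the Poincar\'e lemma gives $\mathcal A$.
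\end{proof}

\section{Removal of the closed double curves.}

\begin{prop}\label{close}
For any admissible family there are properly embedded minimal surfaces which agree outside a compact set with the image of $X_p$, with $p$ arbitrarily close to $0$.
\end{prop}

\begin{proof}
Let $\Gamma_1,\dots,\Gamma_l$ be the double curves, and choose $K$ to contain their tubes. Write $X_f=X_{(f,t(f))}$ for the family of Proposition \ref{exact}. Every contribution to $f$ made in sections 4 and 5 is supported in the tubes. So those sections apply to $X_f$, with $Y_K$ in place of $Y$ and with no parameters $\mathbf t$. They give an embedded surface with
\begin{equation}\label{mult}
H(M)=\sum_j\lambda_j\psi_j,
\end{equation}
where $\psi_j$ is the function $\psi_{\tilde J}$ along $\Gamma_j$. We will make a torus of such surfaces by shifting the handles.

Let $\Theta_\vp$ be the flow on $S$ of the field $-\eta(d)\partial_z$, where $\eta=0$ for $d\le2d_0$ and $\eta=1$ for $d\ge3d_0$. For $\vp\in\R^l$, replace the model along $\Gamma_j$ by
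$$S_*\circ\Theta_{\vp_j}+(\vp_j,0,0),\qquad Z_J\circ\Theta_{\vp_j},$$
and transport $\nu_J$, $\psi_J$ and the solution operators of Proposition \ref{model} by $\Theta_{\vp_j}$. This translates the Scherk surface by $\vp_j$ periods. It does not change $S_*$ where $d\ge3d_0$, so the manifold $\Sigma_\ve$ is fixed. Increasing $\vp_j$ by one has the effect of composing with $T\Theta_1$. This map is the identity where $d\ge3d_0$, so it is a diffeomorphism of $\Sigma_\ve$. Thus we have an action of $\Z^l$, under which the construction of section 4 is equivariant.

Wherever $S_*$ depends on $\vp$, formula \eqref{ansatz} involves only mollified quantities. So $D$ is smooth in $\vp$. The estimates of sections 4 and 5 are uniform for bounded $\vp$, and statements 1 and 2 of Proposition \ref{est} hold for the $\vp$-derivatives as well.

We make the linear map \eqref{inverse} smooth and equivariant as follows. Take a periodic grid in $\R^l$ with mesh comparable to $\ve^{1/50}$. Use \eqref{inverse} at the grid points in $[0,1)^l$, extend to the other grid points by the action, and interpolate with a periodic partition of unity. Moving $\vp$ by one mesh length changes $\partial_g\EE(0)$ by $O(\ve^{1/50-1/100})$, so the contraction argument is unaffected. We obtain solutions $M_\vp$ of \eqref{mult}, smooth in $\vp$ and, by uniqueness, equivariant. At these solutions $\|\partial_\vp\EE\|\le C\ve^{1/5-3/100}$. Hence $\partial_\vp g$ and the $C^1$ norm of $\partial_\vp N$ in the tubes are $O(\ve^{1/6})$.

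Take a compact domain in $\Sigma$ containing $K$ in its interior, and the corresponding domain in $\Sigma_\ve$. With areas measured on these domains, put
$$E(\vp)=\area(M_\vp)-\area(X_f)-\mathcal A(f),\qquad f=f(\vp).$$
The function $E$ is $\Z^l$-periodic, so it has a maximum. The two immersions agree near the boundary, so the boundary terms in their first variations cancel. Writing $V_i=\partial_{\vp_i}M_\vp$, we get from Proposition \ref{exact}
\begin{equation}\label{dE}
\partial_{\vp_i}E=-\sum_j\lambda_j\int\psi_j\,V_i\cdot\nu\,dA .
\end{equation}

On the support of $\psi_j$ the flow $\Theta$ is trivial, and \eqref{ansatz} gives
$$V_i=\ve\delta_{ij}\gamma'+\partial_{\vp_i}\gamma+o(\ve).$$
There, $\psi_j\nu\,dA$ equals $\ve^2$ times the integrand of \eqref{psi}, up to an error $O(\ve^3\ell^{37})$. Since $V_i=O(\ve^{1/6})$, this error contributes $o(\ve^3)$ on each period. Summing over the periods,
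$$\int\psi_j\,V_i\cdot\nu\,dA=\ve\oint_{\Gamma_j}\frac{\gamma_0'}{|\gamma_0'|^2}\cdot\big(\ve\delta_{ij}\gamma'+\partial_{\vp_i}\gamma\big)\,ds+o(\ve^2).$$
By \eqref{gamma}, the second term in the integrand is $\partial_{\vp_i}\sigma$, which has mean zero. So the matrix in \eqref{dE} is $\ve^2\big(\delta_{ij}\oint_{\Gamma_j}ds+o(1)\big)$, and it is invertible. At a maximum of $E$ all the $\lambda_j$ vanish, and $M_\vp$ is minimal. It is smooth by elliptic regularity, and $f\to0$ as $\ve\to0$.
\end{proof}

\section{The proofs of Theorems \ref{thm1} and \ref{thm2}.}

Begin with the admissible family of $P_1$, and apply Proposition \ref{add} to $P_2,\dots,P_m$ in turn. Then Proposition \ref{close} gives a properly embedded minimal surface $M$ which agrees, outside a compact set, with a member $X_p$ of an admissible family for all $m$ planes.

By (c), the surfaces $tM$ converge as $t\to0$ to the union of the planes with multiplicity one. Any two of the planes share a used ray, so (c) also shows that the part of $M$ outside a large ball lies in one component. A minimal surface in $\R^3$ has no compact components, so $M$ is connected. Property (e) gives the Scherk asymptotics. Far out, $M$ is uniformly $C^1$-close on balls of a fixed radius to planes or to translates of finitely many Scherk surfaces, so its curvature is bounded. This proves Theorem \ref{thm1}.

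If $m\ge3$, there are already used rays when $P_m$ is added. By Proposition \ref{add}, the periods along the rays in $P_m$ can be made as small as we wish, while the earlier periods stay near fixed positive values. By (e), Proposition \ref{close} changes all the periods as little as we wish. The ratio of the smallest period to the largest is invariant under similarities, and Theorem \ref{thm2} follows. \qed

\end{document}
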